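\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lel}{\preccurlyeq}
\newcommand{\wt}{\widetilde}
\newcommand{\dbar}{\bar\partial}

\begin{document}

\title[Rate of convergence of Ising spin correlations]{The Sharp Rate of Convergence of Spin Correlations in the Planar Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

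\begin{abstract}
We prove a power-law rate of convergence for the magnetization and the multi-point spin correlations of the critical Ising model in arbitrary bounded simply connected domains. The relative error is bounded by the conformal area of a boundary layer, up to a factor $\delta^{-\varepsilon}$, where $\delta$ is the mesh size. This gives $O(\delta^{1-\varepsilon})$ in smooth domains and $O(\delta^{2\sqrt2-2-\varepsilon})$ in every domain. The critical exponent for a bound uniform over all domains is the root of $B(-p)=1-p$, where $B$ is the universal integral means spectrum; it is strictly less than one. The proof relies on an approximate residue theorem for products of discrete spinors.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The spin field is the basic observable of the Ising model, and Conformal Field Theory predicts exact formulae for the scaling limits of its correlations at criticality. Chelkak, Hongler and Izyurov \cite{CHI} proved these predictions in simply connected domains. They built on Smirnov's discrete holomorphic fermions \cite{Sm,CS} and on the spinor observables of \cite{CI}.

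Their theorem has been extended in several directions. Finitely connected domains, mixed boundary conditions and all primary fields were treated in \cite{CHI2}, and isoradial graphs in \cite{CIM}. A recent preprint \cite{OA2} treats weak non-integrable perturbations in $C^2$ domains. These are limit theorems, and to our knowledge no rate of convergence for spin correlations in general domains has been established. In \cite{CHI,CHI2} the analysis rests on compactness, and the multiplicative normalization is fixed by an iterated limit. Finer information is available in special geometries, for instance from the exact half-plane formulae of \cite{CHM}.

Rates are known for related problems. For the Green function of the random walk, power-law bounds in rough domains were obtained in \cite{KL,BJK}, and more precise results in smooth domains and in sectors in \cite{JK,Be}. A general scheme for power-law convergence of interfaces to SLE was developed in \cite{BR}.

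In this paper we prove an error bound for all spin correlations with $+$ boundary conditions, with no regularity assumption on the boundary. We also identify the best exponent that holds uniformly over all domains.

\subsection{Main results}
We use the conventions of \cite{CHI}. The spins live on the faces of the grid $\delta(1+i)\mathbb Z^2$, and $\beta=\frac12\log(1+\sqrt2)$. A \emph{discrete domain} is a finite edge-connected set of faces whose complement is also edge-connected. We identify it with the corresponding open Jordan polygon, and we write $\E^+_{\Omega_\delta}$ for the expectation with all exterior spins equal to $+1$.

Let $\Omega$ be a bounded simply connected domain and let $d(z)=\operatorname{dist}(z,\partial\Omega)$. Let $\varphi_a:\Omega\to\D$ be a conformal map with $\varphi_a(a)=0$. Put $g_\Omega(z,a)=-\log|\varphi_a(z)|$ and $\rad(a,\Omega)=|\varphi_a'(a)|^{-1}$. The continuous correlations of \cite{CHI} are
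\begin{equation}\label{cft}
\langle\sigma_{a_1}\dots\sigma_{a_n}\rangle_\Omega=\prod_{k=1}^n\rad(a_k,\Omega)^{-\frac18}\Big(2^{-\frac n2}\!\!\sum_{\mu\in\{\pm1\}^n}\!\! e^{-\frac12\sum_{k<m}\mu_k\mu_m g_\Omega(a_k,a_m)}\Big)^{\frac12}.
\end{equation}
By \cite[Theorem 1.2]{CHI}, the relative error
\[
\mathcal E_\delta:=\frac{\E^+_{\Omega_\delta}[\sigma_{a_1}\dots\sigma_{a_n}]}{\mathcal C^n\delta^{n/8}\langle\sigma_{a_1}\dots\sigma_{a_n}\rangle_\Omega}-1
\]
tends to zero as $\Omega_\delta$ approximates $\Omega$. Here $\mathcal C=2^{1/6}e^{\frac32\zeta'(-1)}$, with the sign in the exponent as in \cite{CHI2}.

We call a discrete domain $\Omega_\delta\subset\Omega$ a \emph{$K$-discretization} of $\Omega$ if $d\le K\delta$ on $\partial\Omega_\delta$. In particular, a discrete domain is a $K$-discretization of itself. We call $a_1,\dots,a_n$ \emph{$\kappa$-admissible} if their pairwise hyperbolic distances in $\Omega$ lie in $[\kappa^{-1},\kappa]$; for $n=1$ this is no restriction. The error is controlled by
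\begin{equation}\label{Lambda}
\Lambda_\delta(\Omega,a):=\int_\Omega|\varphi_a'(z)|^2\,\frac{\delta}{\delta+d(z)}\,dA(z),
\end{equation}
a smoothed version of the area of the conformal image of the layer $\{d\le\delta\}$.

\begin{thm}\label{main}
For all $n,\kappa,K\ge1$ and $\varepsilon>0$ there are constants $C,R_0$ with the following property. Let $\Omega$ be any bounded simply connected domain and $\Omega_\delta$ a $K$-discretization of $\Omega$. Let $a_1,\dots,a_n$ be $\kappa$-admissible faces of $\Omega_\delta$ with $d(a_1)\ge R_0\delta$. Then
\[
|\mathcal E_\delta|\le C\,\big(d(a_1)/\delta\big)^{\varepsilon}\,\Lambda_\delta(\Omega,a_1).
\]
\end{thm}

For a conformal map $\psi:\D\to\Omega$, let $I_\psi(t,r)=\int_0^{2\pi}|\psi'(re^{i\theta})|^t\,d\theta$. The integral means spectrum of $\psi$ is $\beta_\psi(t)=\limsup_{r\to1}\log I_\psi(t,r)/\log\frac1{1-r}$.

\begin{cor}\label{fixed}
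Fix $\Omega$, $n$, $K$, and $p\in(0,1)$ with $\beta_\psi(-p)<1-p$. Then $\mathcal E_\delta=O(\delta^p)$, uniformly over $K$-discretizations and over faces $a_1,\dots,a_n$ of $\Omega_\delta$ at a definite distance from $\partial\Omega$ and from each other. In particular, this holds
\begin{itemize}
\item for every $p<1$ if $\Omega$ is convex or has a $C^{1,\alpha}$ boundary;
\item for every $p<2\sqrt2-2=0.828\ldots$ and every bounded simply connected $\Omega$.
\end{itemize}
\end{cor}

The last number comes from the recent theorem of Binder, Ivrii, Prause and Smirnov \cite{BIPS}: $\beta_\psi(t)\le t^2/4$ for bounded univalent $\psi$ and $|t|\le2$.

Let $B(t)$ be the infimum of all $b$ such that $\sup_\psi I_\psi(t,r)=O((1-r)^{-b})$, where the supremum is over univalent $\psi$ with $\psi'(0)=1$. Put
\[
p_*:=\sup\{p\in(0,1):B(-p)<1-p\}.
\]

\begin{thm}\label{sharp}
If $p<p_*$, then under the assumptions of Theorem~\ref{main},
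\begin{equation}\label{unif}
|\mathcal E_\delta|\le C\,(\delta/d(a_1))^p,
\end{equation}
where $C$ and $R_0$ depend only on $n,\kappa,K,p$. If $p>p_*$, this statement is false, already for $n=1$ and $K=3$. Moreover, $\frac45<p_*<1$.
\end{thm}

\begin{rem}
The negative statement concerns the worst case over domains and discretizations. We do not claim a lower bound on $|\mathcal E_\delta|$ for each given pair $(\Omega,\Omega_\delta)$. The endpoint $p=p_*$ and other boundary conditions are not treated. The results of \cite{BIPS,OA1} are used only to obtain the numbers $2\sqrt2-2$ and $\frac45$.
\end{rem}

\subsection{Key steps in the proof}
From now on we rescale to $\delta=1$ and write $\Lambda=\Lambda_1$. For a discrete domain $\Omega$, put
\[
Q(\Omega;a_1,\dots,a_n):=\log\frac{\E^+_\Omega[\sigma_{a_1}\dots\sigma_{a_n}]}{\mathcal C^n\langle\sigma_{a_1}\dots\sigma_{a_n}\rangle_\Omega},
\]
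with $Q=0$ when $n=0$. The first step is a quantitative form of the convergence of logarithmic derivatives \cite[Theorem 1.5]{CHI}.

\begin{thm}\label{step}
Let $a_1,\dots,a_n$ be $\kappa$-admissible faces of a discrete domain $\Omega$, with $R=d(a_1)$ large. Then for $\tau\in\{\pm2,\pm2i\}$,
\[
|Q(\Omega;a_1+\tau,a_2,\dots,a_n)-Q(\Omega;a_1,\dots,a_n)|\le C(\log R)^C\,\Lambda(\Omega,a_1)/R,
\]
where $C=C(n,\kappa)$.
\end{thm}

This controls ratios of correlations, but not their normalization. The next theorem compares two systems that coincide near a boundary arc.

\begin{thm}\label{comp}
Let $\wt\Omega\subset\Omega$ be discrete domains, and let $o,a_2,\dots,a_n$ be $\kappa$-admissible faces of $\Omega$ with $R=d(o)$ large. Assume that either $\wt\Omega=\Omega$ or $n=1$. Let $\phi:\Omega\to\HH$ be conformal with $\phi(o)=i$. Suppose that $\phi^{-1}(\{|w|<100\})$ lies in $\wt\Omega$ and contains none of $a_2,\dots,a_n$. Then
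\[
|Q(\Omega;o,a_2,\dots,a_n)-Q(\wt\Omega;o)-Q(\Omega;a_2,\dots,a_n)|\le CR^\varepsilon\big(\Lambda(\Omega,o)+\Lambda(\wt\Omega,o)\big),
\]
where $C=C(n,\kappa,\varepsilon)$.
\end{thm}

\begin{proof}[Sketch of the proof]
We move the first spin to the boundary along a typical hyperbolic geodesic. Near the boundary, the logarithmic derivatives in each system differ considerably from their continuous counterparts. The main point is that these errors cancel between the two systems. To see this, we express the logarithmic derivatives as residues of products of discrete spinors. Such products satisfy the residue theorem up to an error $O(\Lambda)$ (Proposition~\ref{stokes}), and we apply this on each dyadic scale.
\end{proof}

\begin{proof}[Sketch of the proof of Theorem~\ref{main}]
The case $\wt\Omega=\Omega$ of Theorem~\ref{comp} removes the spins one at a time. The case $n=1$ replaces $\Omega$ by a square, and a square by one twice as large. The errors in the doubling steps are summable, and the limit is zero by \cite{CHI}.
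\end{proof}

\subsection{Organization of the paper}
Section~\ref{s2} recalls the spinor observables and derives Theorem~\ref{main}, Corollary~\ref{fixed} and Theorem~\ref{sharp} from Theorems~\ref{step} and~\ref{comp}. The latter two theorems are proved in Section~\ref{s3}. Sections~\ref{s31} and~\ref{s32} deal with the boundary, Section~\ref{s33} with the branching points, and Sections~\ref{s34}--\ref{s36} combine the estimates.

\section{Holomorphic spinors and correlation functions}\label{s2}

\subsection{Notation}
We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$, where $C$ depends only on $n,\kappa,K,\varepsilon$ and on fixed auxiliary choices. We write $X\lel Y$ or $X=O^*(Y)$ if an additional factor $(\log R)^C$ is allowed. Throughout, $R$ is large and $\varepsilon<\frac14$.

\subsubsection{Graph notation}
The vertices of the grid are the points $x+iy\in\mathbb Z+i\mathbb Z$ with $x+y$ even, and the faces are those with $x+y$ odd. Edges are identified with their midpoints. The corners at a vertex $v$ are $v\pm\frac12$ and $v\pm\frac i2$. Two faces have the same \emph{color} if their difference lies in $2\mathbb Z+2i\mathbb Z$.

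The vertices and edges of a discrete domain $\Omega$ are those of its faces. Any other edge issuing from a vertex of $\Omega$ gives a \emph{boundary half-edge}. We allow exterior fjords one face wide, in which case one edge gives two separate half-edges. These fjords are excluded in \cite{CHI} only for convenience, and they do not affect the local arguments behind the facts quoted below.

On the faces of $\Omega$, and separately on its vertices, we use the Dirichlet Laplacian
\[
Lu(z)=\sum_{z'\sim z}(u(z')-u(z))-k(z)u(z),
\]
where the sum is over neighbors in $\Omega$. For a face, $k$ is the number of exterior neighbors. For a vertex, $k$ is $2(\sqrt2-1)$ times the number of boundary half-edges. Superscripts $\circ$ and $\bullet$ refer to faces and vertices respectively. We put $D=1+d$.

\subsubsection{Conformal maps}
We use the following standard consequences of the Koebe and Beurling estimates; see \cite{Po}. Let $y\in\Omega$ and $\rho=d(y)$. For $j\ge1$ and connected $E\subset\Omega$,
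\begin{equation}\label{koebe}
|\varphi_y^{(j)}|\lesssim\frac{1-|\varphi_y|}{d^j},\qquad 1-|\varphi_y|\lesssim\Big(\frac d\rho\Big)^{\frac12},\qquad \diam\varphi_y(E)\lesssim\Big(\frac{\diam E}{\rho}\Big)^{\frac12},
\end{equation}
and the first bound is two-sided for $j=1$. Consequently,
\begin{equation}\label{Lrange}
(1+\rho)^{-1}\lesssim\Lambda(\Omega,y)\lesssim\rho^{-1/2}.
\end{equation}
Both $\rho$ and $\Lambda(\Omega,y)$ change by a bounded factor when $y$ moves a bounded hyperbolic distance.

\subsection{Discrete spinor observables}
A function $F$ on edges and corners is \emph{s-holomorphic} if, for every corner $c=v+u/2$, the value $F(c)$ is the projection of $F(z)$ onto $u^{-1/2}\R$ for both edges $z$ adjacent to $c$. It satisfies the \emph{boundary condition} if $F(z)\sqrt\nu\in\R$ on each boundary half-edge $z$, where $\nu$ is the outward direction of $z$. A \emph{spinor} is a function on a double cover that changes sign between the sheets.

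Following Smirnov \cite{Sm}, an s-holomorphic $F$ has a primitive $H_F$ on faces and vertices, defined by
\begin{equation}\label{Hdef}
H_F^\circ(w)-H_F^\bullet(v)=2|F(\tfrac12(v+w))|^2
\end{equation}
for incident $v$ and $w$. Its increment between adjacent vertices, or adjacent faces, $x,x'$ is $\re[F(z)^2(x'-x)]$, where $z=\frac12(x+x')$. Along a boundary arc on which the boundary condition holds, $H_F^\circ$ is constant on exterior faces. We always take this constant to be $0$, so that $H_F^\bullet\le0$ on $\partial\Omega$.

By \cite[Theorem 3.12]{CS}, if $F$ is s-holomorphic and $|H_F|\le M$ in a disc of radius $r\ge C$, then at the center of the disc
\begin{equation}\label{reg}
|F|^2\lesssim M/r,\qquad |\nabla F|^2\lesssim M/r^3,
\end{equation}
where $\nabla F$ denotes the differences between neighboring edges.

\begin{prop}[\cite{CHI}]\label{facts}
For distinct faces $a=a_1,a_2,\dots,a_n$ of $\Omega$ there is a spinor $F=F_{[\Omega,a_1,\dots,a_n]}$, branching at these faces, with the following properties.
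\begin{enumerate}
\item $F$ satisfies the boundary condition and is s-holomorphic, except at the source corner $a+\frac12$. The values $F(a+\frac{1\pm i}2)$ have projections $\mp i$ onto $i\R$. The primitive $H_F$ is single-valued if we set $|F(a+\frac12)|=1$.
\item We have
\[
F(a+\tfrac32)=\frac{\E^+_\Omega[\sigma_{a+2}\sigma_{a_2}\dots\sigma_{a_n}]}{\E^+_\Omega[\sigma_a\sigma_{a_2}\dots\sigma_{a_n}]},
\]
and $|F(a+1\pm\frac i2)|$ is the same ratio with $a+1\pm i$ in place of $a+2$. Exterior spins are read as $+1$.
\item There is a full-plane spinor $F_\C$, branching at $a$, such that $F-F_\C$, extended by $0$ at the source, is s-holomorphic near $a$. It satisfies $|F_\C(a+z)|\lesssim(1+|z|)^{-1/2}$. On the corners $v+\frac12$, cut along $\{a+x:x\le0\}$, it equals the discrete harmonic measure of $a+\frac32$.
\item There is a real spinor $G_\C$, discrete harmonic at all corners $v+\frac12$, with $G_\C(a+\frac32)=1$. For some $\vartheta(r)\asymp1$, uniformly for $|z|\asymp r\to\infty$,
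\[
F_\C(a+z)=\vartheta(r)z^{-1/2}+o(r^{-1/2}),\qquad G_\C(a+z)=\vartheta(r)\re z^{1/2}+o(r^{1/2}).
\]
\end{enumerate}
\end{prop}

These are Propositions 2.4 and 3.6, Lemmas 2.6, 2.14, 2.17, 3.2, 3.3 and 3.5, and Remarks 2.7 and 2.15 of \cite{CHI}, in lattice units. In (4) the first asymptotic formula refers to values on edges.

We also need the following form of the sub- and superharmonicity of $H_F$ from \cite{Sm,CS}.

\begin{lem}\label{osc}
Suppose that $F$ is s-holomorphic and single-valued around a vertex $v$, or around a face $w$, and satisfies the boundary condition there if applicable. Then $-LH_F^\bullet(v)$, respectively $LH_F^\circ(w)$, is a nonnegative quadratic form in $F$. It is comparable to the squared oscillation of $F$ over the four surrounding edges.
\end{lem}

\begin{proof}
Let $x_j=\re[F(v+\frac12i^j)e^{ij\pi/4}]$, so that $x_4=-x_0$. On the edge $z$ between the corners $j$ and $j+1$, leading from $v$ to $v'$, one computes
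\[
\re[F(z)^2(v'-v)]=4\sqrt2\,x_jx_{j+1}-2x_j^2-2x_{j+1}^2 .
\]
On a boundary half-edge we have $x_j=x_{j+1}$, and the right side equals $-2(\sqrt2-1)H_F^\bullet(v)$. Hence
\[
-LH_F^\bullet(v)=4\sum_{j=0}^3(x_j^2-\sqrt2\,x_jx_{j+1}).
\]
This form has eigenvalues $0,0,8,8$, and its kernel corresponds to constant $F$. For a face, apply the same computation to $iF$.
\end{proof}

\subsection{Continuous spinors}\label{s23}
The continuous counterpart $f=f_{[\Omega,a_1,\dots,a_n]}$ of $F$ is constructed in \cite[Section 2.5]{CHI}. It transforms as a half-differential. In $\HH$, with marked points $w_1,\dots,w_n$, it has the form
\begin{equation}\label{fH}
f(w)=e^{i\pi/4}P(w)\prod_{j=1}^n\big((w-w_j)(w-\overline w_j)\big)^{-1/2},
\end{equation}
where $P$ is a real polynomial of degree at most $n-1$. For $n=1$, $P=(2\im w_1)^{1/2}$. The spinor is determined by the expansions
\begin{align*}
f(a_1+z)&=z^{-1/2}(1+2\mathcal Az+O(z^2)),\\
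f(a_k+z)&=z^{-1/2}(i\beta_k+O(z)),\qquad \beta_k\in\R,\quad k\ge2.
\end{align*}
By \cite[Lemma 2.21]{CHI}, $\re\mathcal A$ is the derivative of $\log\langle\sigma_{a_1}\dots\sigma_{a_n}\rangle_\Omega$ with respect to $\re a_1$.

Integrating $f^2$ over $\R$ gives
\begin{equation}\label{energy}
\int_\R|f|^2+2\pi\sum_{k\ge2}\beta_k^2=2\pi .
\end{equation}
Let $f_1,f_2$ be two such spinors. Let $u$ be real and bounded on the boundary, and suppose that $f_1f_2u$ is single-valued and meromorphic. Since $f_1f_2\,dz$ is purely imaginary along the boundary,
\begin{equation}\label{contres}
\im\sum\Res(f_1f_2u)=0 .
\end{equation}

\subsection{From a domain to its discretization}
\begin{lem}\label{disc}
Let $\Omega_1$ be a $K$-discretization of $\Omega$, and let $a_1,\dots,a_n\in\Omega_1$ be $\kappa$-admissible in $\Omega$, with $d(a_1)$ large. Then these points are $\kappa'$-admissible in $\Omega_1$ for some $\kappa'=\kappa'(\kappa)$, and
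\[
\Lambda(\Omega_1,a_1)+\Big|\log\frac{\langle\sigma_{a_1}\dots\sigma_{a_n}\rangle_{\Omega_1}}{\langle\sigma_{a_1}\dots\sigma_{a_n}\rangle_\Omega}\Big|\lesssim\Lambda(\Omega,a_1).
\]
Moreover,
\[
\log\frac{\rad(a_1,\Omega)}{\rad(a_1,\Omega_1)}\ge\frac1{2\pi}\operatorname{Area}\varphi_{a_1}(\Omega\setminus\Omega_1).
\]
\end{lem}

\begin{proof}
Let $a$ be one of the points. Put $g=g_\Omega(\cdot,a)$ and $h=g-g_{\Omega_1}(\cdot,a)\ge0$, where the second Green function is extended by zero. Since $h$ is harmonic in $\Omega_1$, it is orthogonal to $g_{\Omega_1}(\cdot,a)$ in the Dirichlet product. Therefore
\[
\int_\Omega|\nabla h|^2=\int_\Omega\nabla h\cdot\nabla g=2\pi h(a)=2\pi\log\frac{\rad(a,\Omega)}{\rad(a,\Omega_1)}.
\]
Outside $\Omega_1$ we have $|\nabla h|=|\nabla g|\ge|\varphi_a'|$, which gives the last claim.

Let $\eta$ be a $1$-Lipschitz cutoff equal to $1$ on $\{d\le K\}$ and to $0$ on $\{d\ge2K\}$. Then $h$ is the harmonic replacement of $\eta g$ in $\Omega\setminus\partial\Omega_1$. By the Dirichlet principle and \eqref{koebe},
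\[
\int|\nabla h|^2\le\int|\nabla(\eta g)|^2\lesssim\int_{d\le2K}|\varphi_a'|^2\lesssim\Lambda(\Omega,a).
\]

The points are joined by Harnack chains of bounded length, made of discs of radii comparable to $d(a_1)$. These discs lie in $\Omega_1$. Hence the points are admissible in $\Omega_1$, and $h(a_k)\lesssim h(a)$ for every $k$. The bound on the correlations now follows from \eqref{cft}.

Finally, $h\lesssim1$ in $\Omega_1$ by the maximum principle. So the map of $\Omega_1$ onto $\D$ has derivative at most $e^h|\varphi_a'|+|\nabla h|\lesssim|\varphi_a'|+|\nabla h|$. Since $1+\operatorname{dist}(\cdot,\partial\Omega_1)\asymp1+d$ in $\Omega_1$, we get $\Lambda(\Omega_1,a)\lesssim\Lambda(\Omega,a)$.
\end{proof}

\subsection{From the comparison theorem to Theorem~\ref{main}}
\begin{proof}[\textbf{Proof of Theorem~\ref{main}}]
By Lemma~\ref{disc} we may assume that $\Omega$ is a discrete domain. Let $R=d(a_1)$. By \eqref{Lrange}, it suffices to prove that $|Q|\lesssim R^\varepsilon\Lambda(\Omega,a_1)$ for every small $\varepsilon$. In particular, logarithmic factors can be ignored.

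Summing Theorem~\ref{step} along a lattice path gives the following.

\smallskip
(M) Suppose that $a_1$ is moved to a face of the same color, along a curve of bounded hyperbolic length that keeps a definite hyperbolic distance from $a_2,\dots,a_n$. Then $Q$ changes by $O^*(\Lambda(\Omega,a_1))$.

\smallskip
\emph{Squares.} Let $S$ be a square of $\ell\times\ell$ faces, with $\ell$ odd, and let $q_\ell$ be the value of $Q(S;\cdot)$ at its center. The conformal maps of a square have derivative $O(1/\ell)$ for central base points, so $\Lambda(S,\cdot)\lesssim\ell^{-1}\log\ell$ there.

Suppose that $S$ lies in a discrete domain $\Omega'$ and has one side on $\partial\Omega'$. Take a face $o'$ at height $c\ell$ above the midpoint of this side. Map $\Omega'$ onto $\HH$ so that $o'$ goes to $i$ and a boundary point outside this side goes to $\infty$. By reflection and Koebe's theorem, the preimage of $\{|w|<100\}$ lies in $S$ if $c$ is a small constant. So Theorem~\ref{comp} applies to $S\subset\Omega'$. Together with (M), it gives
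\begin{equation}\label{flat}
|Q(\Omega';o)-q_\ell|\lesssim\ell^\varepsilon\Lambda(\Omega',o)
\end{equation}
for each face $o$ that has the color of the center of $S$ and lies at bounded hyperbolic distance from it in $\Omega'$. The color can be adjusted by sliding $S$ by one face.

In particular, $|q_{2\ell+1}-q_\ell|\lesssim\ell^{2\varepsilon-1}$. By \cite[Theorem 1.2]{CHI}, $q_\ell\to0$. Summing over the doublings, we get $|q_\ell|\lesssim\ell^{2\varepsilon-1}$.

\smallskip
\emph{The case $n=1$.} Put $o=a_1$ and let $x$ be a nearest boundary point. Let $T$ be a lattice square of side about $\eta R$, centered at an exterior face touching $x$, where $\eta$ is a small constant. Let $T_0$ be the edge-connected component of $T\cap\Omega$ that meets $B(o,R)$. Let $\wt\Omega$ be the component of $\Omega\setminus T_0$ containing $o$. It is a discrete domain, because $T_0$ is adjacent to the exterior of $\Omega$.

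By \eqref{koebe}, $\varphi_o(T_0)$ lies within $O(\sqrt\eta)$ of a point of $\partial\D$. Send this point to $\infty$. For small $\eta$, Theorem~\ref{comp} then applies to $\wt\Omega\subset\Omega$.

Near the point where $[o,x]$ enters $T$, the domain $\wt\Omega$ contains a square of size comparable to $R$ with one side on $\partial T$. Its center is at bounded hyperbolic distance from $o$ in $\wt\Omega$. So \eqref{flat} applies to $\wt\Omega$. In view of \eqref{Lrange}, it remains to check that
\begin{equation}\label{surgery}
\Lambda(\wt\Omega,o)\lesssim\Lambda(\Omega,o)\log R .
\end{equation}

The disc $B(o,R/4)$ contributes $O(1/R)$. Elsewhere, the derivative of the map of $\wt\Omega$ onto $\D$ is at most $|\nabla\wt g|$, where
\[
\wt g=g_{\wt\Omega}(\cdot,o)\le g_\Omega(\cdot,o)\lesssim d\,|\varphi_o'|.
\]
Cover $\Omega$, with bounded overlap, by discs $W$ whose radii are a small multiple of their distance $d_W$ to $\partial\Omega$. If $2W$ misses $T_0$, then $|\nabla\wt g|\lesssim|\varphi_o'|$ in $W$, and the distance to $\partial\wt\Omega$ is comparable to $d_W$ on $W\cap\wt\Omega$.

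Otherwise $d_W\lesssim\eta R$, and $4W$ contains at most one corner of $T$. Reflection in the sides of $T$ gives
\[
|\nabla\wt g|\lesssim|\varphi_o'|\big(1+(d_W/r)^{1/3}\big)\quad\text{in }W,
\]
where $r$ is the distance to the corners of $T$. Finally,
\[
\int_W\frac{1+(d_W/r)^{2/3}}{1+\operatorname{dist}(\cdot,\partial T)}\,dA\lesssim\frac{\operatorname{Area}(W)\log R}{1+d_W}.
\]
Summing over $W$ proves \eqref{surgery}.

\smallskip
\emph{The case $n\ge2$.} Using (M), move $a_1$ a bounded hyperbolic distance toward the boundary. We can reach a face $o$ for which the hypothesis of Theorem~\ref{comp} holds with $\wt\Omega=\Omega$. Then
\[
Q(\Omega;a_1,\dots,a_n)=Q(\Omega;o)+Q(\Omega;a_2,\dots,a_n)+O(R^\varepsilon\Lambda(\Omega,a_1)),
\]
and we conclude by induction.
\end{proof}

\subsection{The exponents}
\begin{proof}[\textbf{Proof of Corollary~\ref{fixed} and Theorem~\ref{sharp}}]
Here we restore $\delta$. Let $\psi=\varphi_a^{-1}$ and $0<p<1$. By \eqref{koebe},
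\[
\Lambda_\delta(\Omega,a)\le\delta^p\int_\D d(\psi(w))^{-p}\,dA(w)\lesssim\delta^p\int_0^1(1-r)^{-p}I_\psi(-p,r)\,dr .
\]
The last integral is finite if $\beta_\psi(-p)<1-p$. It is $O(d(a)^{-p})$, uniformly in $\Omega$, if $B(-p)<1-p$. Both spectra are convex and vanish at $0$, so each condition defines an open interval of $p$. Increasing $p$ slightly therefore absorbs the factor $(d(a_1)/\delta)^\varepsilon$. This proves \eqref{unif} and the first claim of the corollary.

In convex and in $C^{1,\alpha}$ domains, $|\psi'|$ is bounded below. In general $\beta_\psi(-p)\le p^2/4$ by \cite{BIPS}, and $p^2/4<1-p$ for $0<p<2\sqrt2-2$. This completes the proof of the corollary.

The classical lower bound $B(-1)>0$ \cite[Chapter 8]{Po} gives $p_*<1$. By \cite[Theorem 1.1]{OA1}, $B(-1)<\frac14$. Since $B(-p)\le pB(-1)$ by H\"older's inequality, we get $p_*>\frac45$.

Now suppose that \eqref{unif} holds for $n=1$ and $K=3$ with an exponent $q\in(p_*,1)$. Let $\psi$ be bounded and univalent with $\psi'(0)=1$, and let $\Omega=\psi(\D)$. Translate $\Omega$ so that $a=\psi(0)$ is a face. Among the faces contained in $\{d\ge\delta\}$, take the edge-connected component of $a$ and fill in its holes. Because $\Omega$ is simply connected, the result $\Omega_\delta$ still lies in $\{d\ge\delta\}$. It is a $3$-discretization of $\Omega$.

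Apply \eqref{unif} to the pairs $(\Omega,\Omega_\delta)$ and $(\Omega_\delta,\Omega_\delta)$. The discrete expectation is the same in both, so
\[
\log\frac{\rad(a,\Omega)}{\rad(a,\Omega_\delta)}\lesssim\delta^q .
\]
By the last claim of Lemma~\ref{disc}, $\operatorname{Area}\{w:d(\psi(w))<\delta\}\lesssim\delta^q$ for all small $\delta$. Hence, for $p<q$,
\[
\int_\D\big((1-|w|)|\psi'(w)|\big)^{-p}\,dA(w)\le C_p .
\]
By Fatou's lemma this also holds for unbounded $\psi$. Since $I_\psi(-p,r)$ increases with $r$, we obtain $B(-p)\le1-p$ for all $p<q$. By convexity the inequality is then strict for all $p<q$. Thus $p_*\ge q$, a contradiction.
\end{proof}

\section{Proofs of the main estimates, Theorems \ref{step} and \ref{comp}}\label{s3}

In this section $\Omega$ is a discrete domain.

\subsection{Harmonic majorants}\label{s31}
Fix a base point $y$ with $\rho=d(y)$ large. For a face $z$, let $\omega(z)=1-|\varphi_y(z)|$. For a vertex or an edge, use the value at an incident face of $\Omega$.

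Near each boundary point, $\Omega$ is a sector of opening $\frac\pi2$, $\pi$ or $\frac{3\pi}2$ and of definite radius. Reflection and Harnack's inequality therefore show that the image of a face $z$ has diameter comparable to $\omega(z)/D(z)$, even at the boundary. They also show that $\omega$ is comparable on faces that touch. Thus
\begin{equation}\label{omega}
\sum_z\omega^2D^{-3}\asymp\Lambda(\Omega,y),\qquad\omega\lesssim(D/\rho)^{1/2}.
\end{equation}

Let $G$ be the Green function of $-L$ on either lattice. The exterior is connected and unbounded. So a walk started at distance at most $\ell$ from the boundary is killed within $O(\ell^2)$ steps with probability bounded below. This gives the standard bounds
\begin{equation}\label{green}
\sum_{z:\,D(z)\le\ell}G(x,z)\lesssim\ell^2,\qquad G(x,z)\lesssim1+\log_+\frac{D(z)}{1+|x-z|}.
\end{equation}
Hardy's inequality $\int u^2d^{-2}\le16\int|\nabla u|^2$ holds for $u\in H^1_0$ in any simply connected domain \cite{An}. Applied to a piecewise linear interpolation, it gives
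\begin{equation}\label{hardy}
\sum u^2D^{-2}\lesssim-\sum u\,Lu .
\end{equation}

Let $\theta\ge0$ be a smooth function on $\partial\D$, and let $\Theta$ be its harmonic extension composed with $\varphi_y$. On either lattice, let $\Theta^\circ$ or $\Theta^\bullet$ solve $Lu=-k\Theta$. These solutions are nonnegative. The energy estimate in the next lemma is modeled on C\'ea's lemma from finite element theory.

\begin{lem}\label{fem}
The difference $e=\Theta^\circ-\Theta$ or $e=\Theta^\bullet-\Theta$ satisfies
\[
|e|\lesssim\rho^{-1/2},\qquad\sum e^2D^{-2}\lesssim\Lambda(\Omega,y).
\]
\end{lem}

\begin{proof}
We have $Le(z)=-\sum_{z'\sim z}(\Theta(z')-\Theta(z))=O(\omega D^{-3})$. Away from the boundary this follows from Taylor's formula and \eqref{koebe}. For $D\lesssim1$, each term is $O(\omega)$. By \eqref{omega} and \eqref{green},
\[
|e(x)|\lesssim\rho^{-1/2}\sum_z G(x,z)D(z)^{-5/2}\lesssim\rho^{-1/2}.
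\]
By \eqref{hardy}, $\sum e^2D^{-2}\lesssim\sum|e|\,\omega D^{-3}$. The Cauchy--Schwarz inequality then gives $\sum e^2D^{-2}\lesssim\sum\omega^2D^{-4}\lesssim\Lambda(\Omega,y)$.
\end{proof}

Fix a small $r>0$. For $\zeta\in\partial\D$, let $W_r=\varphi_y^{-1}(B(\zeta,r))$.

\begin{lem}\label{major}
\textup{(i)} If $0\le u\le1$ and $Lu\ge0$ in $W_{5r}$, then $u\lesssim\omega+\rho^{-1/2}$ in $W_r$.

\textup{(ii)} Let $F$ be s-holomorphic in $W_{5r}$, satisfy the boundary condition there, and have $|H_F|\le1$ there. Then there is a function $m\ge0$ on $W_r$ such that
\[
|F|^2\lesssim mD^{-1},\qquad|\nabla F|^2\lesssim mD^{-3},\qquad\sum_{W_r}m^2D^{-3}\lesssim\Lambda(\Omega,y).
\]
\end{lem}

\begin{proof}
Choose $\theta$ that vanishes exactly on the closed arc $|w-\zeta|\le3r$. Then $\Theta\lesssim\omega$ in $W_{2r}$ and $\Theta\gtrsim1$ outside $W_{4r}$. By Lemma~\ref{fem}, also $\Theta^\circ,\Theta^\bullet\gtrsim1$ outside $W_{4r}$. The maximum principle gives $u\lesssim\Theta^\circ$ or $u\lesssim\Theta^\bullet$ in $W_{4r}$, according to the lattice. This proves (i).

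Apply the same bound to $(H_F^\circ)_+$ and $(-H_F^\bullet)_+$, which are subharmonic by Lemma~\ref{osc}. Since $H_F^\bullet\le H_F^\circ$ at incident points, we get $|H_F|\lesssim m$. Here $m(z)$ is the maximum of $\Theta^\circ$ and $\Theta^\bullet$ over the points within a fixed number of lattice steps of $z$ in $\Omega$.

By Harnack's inequality, $m$ is comparable to $m(z)$ on $B(z,cd(z))$. The pointwise bounds follow from \eqref{reg}, or from \eqref{Hdef} when $D\lesssim1$. The bound on the sum follows from \eqref{omega} and Lemma~\ref{fem}.
\end{proof}

\subsection{An approximate Stokes formula}\label{s32}
For a function $P$ on edges and a smooth function $\Phi$, put
\[
J(P,\Phi):=\im\sum_zP(z)\,\dbar\Phi(z),
\]
where the sum is over the edges that have both faces in $\Omega$. If $P$ is a product of two continuous spinors and $\Phi$ is real on the boundary and vanishes near the singularities, the corresponding integral is zero. The discrete statement is as follows.

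\begin{prop}\label{stokes}
Let $\Phi\circ\varphi_y^{-1}$ be real on $\partial\D$ and have $C^2(\overline\D)$ norm at most $b$. Suppose that the following holds on the preimage of a fixed-size neighborhood of its support: $F_1$ and $F_2$ are s-holomorphic, have no branching points, satisfy the boundary condition, and $|H_{F_j}|\le M_j$. Then
\[
|J(F_1F_2,\Phi)|\lesssim\sqrt{M_1M_2}\;b\,\Lambda(\Omega,y).
\]
The functions $F_1,F_2,\Phi$ may be spinors, provided that their product is single-valued.
\end{prop}

\begin{proof}
Normalize so that $M_1=M_2=b=1$. By a partition of unity, we may assume that the support of $\Phi$ lies in the preimage of a small disc. This disc is either centered on $\partial\D$ or at a definite distance from it. Choose branches on it. In the first case, take $m$ from Lemma~\ref{major}. In the second case, $m=1$ has the same properties, by \eqref{reg} and \eqref{Lrange}.

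Let $Z=\frac14(H_{F_1+F_2}-H_{F_1-F_2})$, whose increments are $\re[F_1F_2\,dz]$. By polarization in Lemma~\ref{osc}, $|LZ|\lesssim mD^{-3}$ away from the boundary. For $D\lesssim1$ we have $|Z|\lesssim m$, by \eqref{Hdef} and because $Z$ vanishes on exterior faces. Write $\Phi=\xi+i\eta$. Then $|\eta|\lesssim\omega$.

Let the edge $z$ have endpoints $v,v'$ and faces $w,w'$, with $w'-w=i(v'-v)$. Let $d^\bullet$ and $d^\circ$ denote the increments from $v$ to $v'$ and from $w$ to $w'$. With $\tau=v'-v$, we have
\[
F_1F_2\,\tau=d^\bullet Z-i\,d^\circ Z,\qquad 2\overline\tau\,\dbar\Phi=d^\bullet\Phi+i\,d^\circ\Phi+O(\omega D^{-2}).
\]
Multiplying these identities and using $|\tau|^2=2$, we get
\[
4\im(F_1F_2\,\dbar\Phi)=d^\bullet Z\,d^\bullet\eta+d^\circ Z\,d^\circ\eta+d^\bullet Z\,d^\circ\xi-d^\circ Z\,d^\bullet\xi+O(m\omega D^{-3}).
\]
Now sum over $z$.

In the first two terms, collect the coefficient of each value of $\eta$. It equals $-LZ$ away from the boundary and is $O(m)$ at the boundary.

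In the last two terms, collect the coefficient of each value of $Z$. Away from the boundary it is the sum of the increments of $\xi$ around a closed loop, and so it vanishes. At the boundary it is $O(\omega)$.

The total is therefore $O(\sum m\omega D^{-3})$. This is $O(\Lambda(\Omega,y))$ by the Cauchy--Schwarz inequality, \eqref{omega} and Lemma~\ref{major}.
\end{proof}

\subsection{Analysis near the singularities}\label{s33}
Here $z$ is a coordinate centered at a face, and $r$ is large. We replace $r$ by a fixed fraction of itself without comment. We write $V\approx z^\gamma g$ \emph{with bound $M$} if $g$ is holomorphic in $|z|<r$, $|g|\lesssim M$, and on edges with $C\le|z|\le r$,
\[
|V(z)-z^\gamma g(z)|\lesssim M|z|^{\gamma-1}\log|z| .
\]

\begin{lem}\label{local}
\textup{(i)} Let $\gamma\in\{-\frac12,0,\frac12\}$. Let $V$ be s-holomorphic in $5\le|z|\le r$, with the monodromy of $z^\gamma$, and let $|V|\le M(1+|z|)^\gamma$. Then $V\approx z^\gamma g$ with bound $M$. In particular, $F_\C\approx\vartheta z^{-1/2}$ for an absolute constant $\vartheta>0$.

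\textup{(ii)} Let $V$ be a spinor, s-holomorphic in the whole disc $|z|\le r$, with $V(\frac12)=0$. Suppose that $|V|\le Mr^{1/2}$ for $\frac r2\le|z|\le r$. Then $|V|\lesssim M(1+|z|)^{1/2}$, $V\approx z^{1/2}g$ with bound $M$, and
\[
V(\tfrac32)=\vartheta^{-1}\re g(0)+O(Mr^{-1}\log r).
\]

\textup{(iii)} If in \textup{(i)} $\gamma=-\frac12$ and $V$ is s-holomorphic in the whole disc, then $g$ can be chosen with $g(0)\in i\R$.
\end{lem}

\begin{proof}
Write $V=X$ on the corners $v+\frac12$ and $V=iY$ on the corners $v-\frac12$. The real functions $X,Y$ satisfy the discrete Cauchy--Riemann equations, and the value of $V$ on an edge is the sum of the two adjacent values $X$ and $iY$ \cite[Remark 3.1]{CHI}. In particular, $X$ and $Y$ are discrete harmonic away from the origin.

(i) The differences of order $j$ of $X$ and $Y$ are $O(M|z|^{\gamma-j})$. Interpolate each of them bilinearly on its own lattice, and multiply by a fixed cutoff vanishing near the origin. This gives $V^\sharp=X^\sharp+iY^\sharp$ with
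\[
V^\sharp-V=O(M|z|^{\gamma-1})\quad\text{on edges},\qquad\dbar V^\sharp=O(M(1+|z|)^{\gamma-2}).
\]
The function $z^{-\gamma}V^\sharp$ is single-valued, and its $\dbar$-derivative is $O(M(1+|z|)^{-2})$. The Cauchy transform of this derivative is $O(M\log(2+|z|)/(1+|z|))$. Subtracting it from $z^{-\gamma}V^\sharp$ leaves the required holomorphic function $g$.

The discrete Laplacian of $X-\re(z^\gamma g)$ is $O(M|z|^{\gamma-4})$. Hence the differences of $X-\re(z^\gamma g)$ are $O(M|z|^{\gamma-2}\log|z|)$, which we use below.

For $F_\C$ we may take $r=\infty$. Then $g$ is a constant $\vartheta$ by Liouville's theorem. By Proposition~\ref{facts}(4), $\vartheta=\lim\vartheta(r)>0$.

(ii) As in \cite{CHI}, we symmetrize and use the Beurling estimate. The branching can spoil the harmonicity of $X$ only at $-\frac12$, where the defect is a multiple of $Y(\frac12)$. Since $Y(\frac12)=0$, $X$ is harmonic everywhere.

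Split $X$ into its even and odd parts under $z\mapsto\bar z$, on the sheet cut along the negative half-line. The even part is a harmonic spinor vanishing on the negative half-line. The odd part is one vanishing on the positive half-line. The discrete Beurling estimate \cite{LL} bounds both by $CM(1+|z|)^{1/2}$. Summing the Cauchy--Riemann equations from the corner $\frac12$ gives the same bound for $Y$. So (i) applies with $\gamma=\frac12$.

Let $X_\C$ be the real component of $F_\C$. It is harmonic except at $\frac32$, where its Laplacian is a constant $-c_0<0$. Let $\chi$ be a smooth radial cutoff at scale $r$, equal to $1$ near the origin. Green's formula gives the exact identity
\begin{equation}\label{wronsk}
c_0X(\tfrac32)=\sum_{z\sim z'}(\chi(z)-\chi(z'))\big(X_\C(z)X(z')-X(z)X_\C(z')\big).
\end{equation}
Replace $X_\C$ and $X$ by $\vartheta\re z^{-1/2}$ and $\re(z^{1/2}g)$, and replace the sum by an integral. The total error is $O(Mr^{-1}\log r)$. The integral is an average over circles of the flux of the Wronskian of these two harmonic functions. By orthogonality of Fourier modes, it is an absolute constant times $\re g(0)$. Thus
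\[
X(\tfrac32)=c_1\re g(0)+O(Mr^{-1}\log r)
\]
for an absolute constant $c_1$.

The identity \eqref{wronsk} also holds with $G_\C$ in place of $X$. Letting $r\to\infty$ and using Proposition~\ref{facts}(4), we get $1=c_1\vartheta$.

(iii) The map $V\mapsto V^*(z)=\overline{V(\bar z)}$ preserves s-holomorphicity. The spinor $V+V^*$ vanishes at $\frac12$, so by (ii) it is $\approx z^{1/2}g_+$ with bound $M/r$. By (i), $V-V^*\approx z^{-1/2}(g-g^*)$, and $(g-g^*)(0)\in i\R$. Taking the half-sum proves the claim.
\end{proof}

\subsection{A priori estimates along a typical geodesic}\label{s34}
We now work in the setting of Theorem~\ref{comp}. Put
\[
\Lambda:=\Lambda(\Omega,o)+\Lambda(\wt\Omega,o),\qquad t_0:=R^\varepsilon\Lambda,\qquad\psi:=\phi^{-1}.
\]
The distance from $o$ to $\partial\wt\Omega$ is comparable to $R$. So \eqref{Lrange} gives $R^{\varepsilon-1}\lesssim t_0\lesssim R^{\varepsilon-1/2}$.

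\begin{lem}\label{geod}
There are $x_0\in[-1,1]$ and $x_\pm\in\pm[22,23]$ such that $d(\psi(x+iR^{-2}))\le1$ for $x=x_0,x_\pm$, and
\[
\Lambda(\Omega,\psi(x_0+is))\lel\Lambda/s\qquad\text{for }R^{-1}\le s\le100.
\]
\end{lem}

\begin{proof}
The function $\log\psi'$ has bounded Bloch norm. Hence, on a bounded interval,
\[
\int\log^2\Big|\frac{\psi'(x+is)}{\psi'(i)}\Big|\,dx\lesssim\log\frac1s
\]
for small $s$ \cite[Chapter 8]{Po}. Take $s=R^{-2}$ and recall that $|\psi'(i)|\asymp R$. Outside a set of $x$ of measure $O(1/\log R)$, we get $|\psi'(x+is)|\le R^{3/2}$, and so $d(\psi(x+is))\le1$.

Next,
\[
\Lambda(\Omega,\psi(x+is))=\int_\HH\frac{4s^2}{|w-x+is|^4}\,\frac{dA(w)}{D(\psi(w))},\qquad\int_{-1}^1\frac{s^2\,dx}{|w-x+is|^4}\lesssim\frac1{s\,|w+i|^4}.
\]
So the average of $\Lambda(\Omega,\psi(x+is))$ over $x\in[-1,1]$ is $O(\Lambda/s)$. Apply Markov's inequality to each of the $O(\log R)$ dyadic values of $s$. Intermediate values of $s$ are at bounded hyperbolic distance from dyadic ones.
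\end{proof}

Translate $\phi$ so that $x_0=0$. Put $z_s=\psi(is)$ and $N_s=\{z\in\overline\Omega:|\phi(z)|\le s\}$. The lattices of $\Omega$ and $\wt\Omega$ coincide in $N_{90}$. By \eqref{Lrange} and Lemma~\ref{geod}, for $t_0\le s\le100$,
\begin{equation}\label{scales}
1/d(z_s)\lesssim\Lambda(\Omega,z_s)\lel\Lambda/s,\qquad\text{hence}\quad d(z_s)\ge R^{\varepsilon/2}.
\end{equation}

\begin{lem}\label{decay}
Let $t_0\le s'\le s\le50$. If $u\ge0$ and $Lu\ge0$ in $N_s$, then
\[
\max_{N_{s'}}u\lesssim\frac{s'}s\max_{N_s}u .
\]
\end{lem}

\begin{proof}
Lemma~\ref{major}(i) with base point $z_s$ gives this bound with the factor $s'/s+d(z_s)^{-1/2}$. By \eqref{scales}, that suffices when $s'/s\ge R^{-\varepsilon/4}$. The general case follows in $O(1/\varepsilon)$ iterations.
\end{proof}

Let $a\in N_2$ be a face with $d(a)\le R^{C}$, and put $t=\max(|\phi(a)|,t_0)$. Set
\[
F=F_{[\Omega,a,a_2,\dots,a_n]},\qquad\wt F=F_{[\wt\Omega,a]},\qquad U=F-\wt F .
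\]
The spinor $U$ is defined in $N_{90}$, with the sheets matched at the source. By Proposition~\ref{facts}(3), it is s-holomorphic there if we set $U(a+\frac12)=0$. Because of this zero, the values of $U$ around the face $a$ are those of a non-branching s-holomorphic function. Lemma~\ref{osc} therefore gives $LH_U^\circ\ge0\ge LH_U^\bullet$ throughout $N_{90}$, as in \cite[Remark 3.8]{CHI}.

\begin{lem}\label{apriori}
We have $|H_F|,|H_{\wt F}|\lel1$ everywhere. Moreover, for $t\le s\le20$,
\[
|H_F|,\,|H_{\wt F}|\lel t/s\quad\text{outside }N_s,\qquad|H_U|\lel ts\quad\text{in }N_s .
\]
\end{lem}

\begin{proof}
We treat $H=H_F$; the argument for $\wt F$ is the same. By Griffiths' inequalities, the ratios in Proposition~\ref{facts}(2) are bounded above and below by absolute constants. So $F$ is bounded on the edges at $a+1$, and $LH^\bullet(a+1)=O(1)$.

Take $\Theta^\bullet$ as in Section~\ref{s31}, with base point $o$. The operator $L$ is symmetric, and $H^\bullet\le0$ on $\partial\Omega$. Hence $\sum\Theta^\bullet LH^\bullet=-\sum k\Theta H^\bullet\ge0$, and so
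\begin{equation}\label{flux}
\sum_{v\ne a+1}\Theta^\bullet(v)\,|LH^\bullet(v)|\lesssim\Theta^\bullet(a+1).
\end{equation}

For $k\ge2$, $F$ changes sign around $a_k$. By Lemma~\ref{osc}, $|F|^2$ on the edges of $a_k$ is therefore at most a constant times the sum of $|LH^\bullet|$ over the vertices of $a_k$. The same bound then holds for $c_k:=|LH^\circ(a_k)|$. Taking $\theta\equiv1$ in \eqref{flux} gives $c_k\lesssim1$. It also bounds the oscillation of $F$ around $a\pm i$, so $|LH^\circ(a)|\lesssim1$.

At all other points, $LH^\circ\ge0\ge LH^\bullet$. Thus
\begin{equation}\label{sandwich}
H^\bullet\ge-CG^\bullet(\cdot,a+1),\qquad H^\circ\le CG^\circ(\cdot,a)+\sum_{k\ge2}c_kG^\circ(\cdot,a_k).
\end{equation}
Since $H^\bullet\le H^\circ$ at incident points, \eqref{green} gives $|H|\lesssim\log R$. This part of the argument does not use the sets $N_s$, so it is also valid in the setting of Theorem~\ref{step}.

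Now choose $\theta$ vanishing exactly on the arc corresponding to $[-50,50]$. Then $L\Theta^\bullet=0$ in $N_{50}$, so $\Theta^\bullet(a+1)\lesssim t$ by Lemma~\ref{decay}. By Lemma~\ref{fem}, $\Theta^\bullet\gtrsim1$ near $a_k$. So \eqref{flux} gives $c_k\lesssim t$.

Let $z\notin N_s$. Then $G(z,\cdot)$ is harmonic in $N_{s/2}$, and it is $O(1)$ there by \eqref{green} and Koebe's theorem. If $s\ge4t$, Lemma~\ref{decay} gives $G^\circ(z,a)\lesssim t/s$, and likewise for $G^\bullet(\cdot,a+1)$. For $s<4t$ the logarithmic bound suffices. With \eqref{sandwich}, this proves the bound on $H$ outside $N_s$.

To bound $H_U$, consider the image under $\psi$ of the broken line through $x_-$, $x_-+21i$, $x_++21i$, $x_+$. On each vertical side, stop at the first point from above where $d\le10$, and join that point to $\partial\Omega$ by a shortest segment. By Lemma~\ref{geod}, this gives a crosscut along which $\int|dz|/D\lesssim\log R$. By \eqref{koebe}, it lies in $N_{35}$ and encloses $N_{20}$.

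Within a bounded number of lattice steps of the crosscut we have $|U|^2\lel t/D$, by the bounds on $H_F$ and $H_{\wt F}$ together with \eqref{reg} and \eqref{Hdef}. Summing increments from the boundary gives $|H_U|\lel t$ there. By the maximum principle, $|H_U|\lel t$ in $N_{20}$. Now apply Lemma~\ref{decay} to $(H_U^\circ)_+$ and $(-H_U^\bullet)_+$.
\end{proof}

\subsection{The residue computation}\label{s35}
Let $f,\wt f$ be the continuous counterparts of $F,\wt F$, with coefficients $\mathcal A,\beta_k$ and $\wt{\mathcal A}$ as in Section~\ref{s23}.

\begin{prop}\label{deriv}
Let $a\in N_2$ satisfy $t=|\phi(a)|\ge t_0$ and $\im\phi(a)\asymp t$. Then
\[
U(a+\tfrac32)=2\re(\mathcal A-\wt{\mathcal A})+O^*(\Lambda/d(a)).
\]
\end{prop}

\begin{proof}
\emph{Local expansions.} Let $r=c\,d(a)$ with $c$ a small constant. By \eqref{scales}, $1/r\lel\Lambda/t$. We apply Lemma~\ref{local}, with the bounds given by Lemma~\ref{apriori} and \eqref{reg}. Applying part (ii) to $F-F_\C$, $\wt F-F_\C$ and $U$, we get, in the local coordinate at $a$,
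\begin{equation}\label{ata}
F\approx\vartheta z^{-1/2}(1+zg),\qquad\wt F\approx\vartheta z^{-1/2}(1+z\wt g),\qquad U\approx\vartheta z^{1/2}h .
\end{equation}
Here $|g|,|\wt g|\lel1/r$ and $|h|\lel t/r$, and
\begin{equation}\label{tips}
F(a+\tfrac32)=1+\re g(0)+O^*(r^{-2}),\qquad U(a+\tfrac32)=\re h(0)+O^*(tr^{-2}).
\end{equation}
The analogous formula holds for $\wt F(a+\frac32)$. Near $a_k$, $k\ge2$, parts (iii) and (i) give
\begin{equation}\label{atak}
F\approx\vartheta z^{-1/2}(i\widehat\beta_k+O(z)),\qquad\wt F\approx\vartheta p_k(z),
\end{equation}
where $\widehat\beta_k\in\R$, $|\widehat\beta_k|\lel t^{1/2}$, and $p_k$ is holomorphic.

\smallskip
\emph{The approximate residue theorem.} For each marked point $b$, let $\chi_b$ be a smooth cutoff at scale $c\,d(b)$ that equals $1$ near $b$. Let $u$ be a test function, holomorphic off the marked points and real on the boundary. Put $\Phi=(1-\sum_b\chi_b)u$.

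Use a partition of unity to split $\Phi$ into pieces indexed by dyadic $s\in[t,2]$. The piece with index $s$ is supported where $|\phi|\asymp s$, except that the first piece covers all of $N_t$ and the last piece extends to $\infty$. Let $M_j(s)$ bound $|H_{F_j}|$ near the support of this piece. Let $b(s)$ bound $|u|$ there, which by reflection also bounds the $C^2$ norm. Proposition~\ref{stokes} with base points $z_s$, together with \eqref{scales}, gives
\begin{equation}\label{book}
|J(F_1F_2,\Phi)|\lel\sum_s\sqrt{M_1(s)M_2(s)}\;b(s)\,\frac\Lambda s .
\end{equation}

On the other hand, $\dbar\Phi$ is supported in the annuli around the marked points. In each annulus, replace $F_1$ and $F_2$ by their expansions \eqref{ata} or \eqref{atak}, and replace the sum by an integral. The annulus around $b$ then contributes $\pi\im\Res_b$ of the product of $u$ with the two expansions. The error is $O^*(\sqrt{M_1M_2}\sup|u|/d(b))$, which is dominated by the right side of \eqref{book}. Thus \eqref{contres} holds for the local expansions, up to the error \eqref{book}.

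We use this three times. Write $w=\phi(z)$ and $w_k=\phi(a_k)$, with $a_1=a$. Steps 1 and 2 are needed only if $n\ge2$, and then $\wt\Omega=\Omega$.

\smallskip
\emph{Step 1: the values $p_k(0)$.} Take $F_1=F_2=\wt F$ and
\[
u=\frac\lambda{w-w_k}+\frac{\overline\lambda}{w-\overline w_k}+\text{const},\qquad|\lambda|=1,
\]
with the real constant chosen so that $u=0$ at $w=0$. Then $b(s)\lesssim s$, and \eqref{book} is $O^*(\sum_st\Lambda/s)=O^*(\Lambda)$.

The residue at $a$ is $u(a)$, both for the discrete and for the continuous spinor. Subtracting \eqref{contres} and varying $\lambda$, we get $|p_k(0)^2-\wt f(a_k)^2|\lel\Lambda|\phi'(a_k)|$. By \eqref{fH}, $|\wt f(a_k)|^2\asymp t|\phi'(a_k)|$. Since $\Lambda/t\le R^{-\varepsilon}$, it follows that
\begin{equation}\label{pk}
p_k(0)/\wt f(a_k)=\pm1+O^*(\Lambda/t).
\end{equation}

\emph{Step 2: the coefficients $\widehat\beta_k$.} Let $f_k$ be the continuous spinor with the same branching points as $f$, but with its source at $a_k$. Take $F_1=F$, $F_2=\wt F$ and $u=t^{1/2}f_k/\wt f$. By \eqref{fH},
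\[
u=\Big(\frac t{2\im w_1}\Big)^{1/2}P(w)\prod_{j\ge2}\big((w-w_j)(w-\overline w_j)\big)^{-1/2}.
\]
The coefficients of $P$ are bounded by \eqref{energy}. So $u$ is real and bounded on the boundary, and it has bounded derivative in $|w|\le50$.

The leading coefficient of $f_k$ at $a$ is imaginary, so $\re u(a)=0$. As $u$ is real at $w=0$, its value there is $O(t)$. Therefore $b(s)\lesssim s$, and the error is again $O^*(\Lambda)$.

The residue at $a$ is $u(a)$. By \eqref{pk}, the residue at $a_j$ is $\pm t^{1/2}i\widehat\beta_j\gamma_j+O^*(\Lambda)$, where $\gamma_j$ is the leading coefficient of $f_k$ at $a_j$. Here $\gamma_k=1$, while for $j\ne k$ the number $\gamma_j$ is imaginary and bounded. So only $j=k$ contributes to the imaginary part:
\[
\im u(a)\pm t^{1/2}\widehat\beta_k=O^*(\Lambda).
\]
By \eqref{contres}, $\im u(a)+t^{1/2}\beta_k=0$. Hence $\beta_k=\pm\widehat\beta_k+O^*(\Lambda t^{-1/2})$. Since $|\widehat\beta_k|\lel t^{1/2}$ and $\Lambda\le t$,
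\begin{equation}\label{betak}
\widehat\beta_k^2=\beta_k^2+O^*(\Lambda).
\end{equation}

\emph{Step 3: the coefficient $h(0)$.} Take
\[
u=\frac\lambda{w-w_1}+\frac{\overline\lambda}{w-\overline w_1},\qquad\lambda=i\,d(a)\,\phi'(a).
\]
Then $|\lambda|\asymp t$, $b(s)\lesssim t/s$, and the principal part of $u$ at $a$ is $i\,d(a)/(z-a)$.

Define $\wt u$ in the same way, with the same principal part, using a conformal map $\wt\phi:\wt\Omega\to\HH$. Choose $\wt\phi$ so that $\wt\phi\circ\psi(w)=w+O(w^2)$ and so that its pole is outside $N_{99}$. By reflection, $\wt\phi\circ\psi$ is univalent in $|w|<99$, and so it obeys the Koebe estimates. Hence $|\wt u|\lesssim t$ outside $N_3$. The difference $u-\wt u$ is holomorphic in $N_{50}$ and real on the boundary. By reflection and the maximum principle, it is $O(t)$ there.

Let $\wt\Phi=(1-\chi_a)\wt u$. Let $\chi$ be a smooth cutoff in $w$ that equals $1$ on $N_5$ and is supported in $N_8$. Then
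\begin{align*}
J(F^2,\Phi)-J(\wt F^2,\wt\Phi)={}&J(U(F+\wt F),\chi\Phi)+J(\wt F^2,\chi(\Phi-\wt\Phi))\\
&+J(F^2,(1-\chi)\Phi)-J(\wt F^2,(1-\chi)\wt\Phi).
\end{align*}
By \eqref{book} and Lemma~\ref{apriori}, the first two terms are bounded, up to logarithms, by
\[
\sum_s\sqrt{ts\cdot\frac ts}\cdot\frac ts\cdot\frac\Lambda s\lesssim\Lambda\qquad\text{and}\qquad\sum_s\frac ts\cdot t\cdot\frac\Lambda s\lesssim\Lambda .
\]
The last two terms are $O^*(t^2\Lambda)$, by Proposition~\ref{stokes} in $\Omega$ and in $\wt\Omega$ with base point $o$.

Now evaluate the left side on the annuli. Near $a$ we write
\[
F^2u-\wt F^2\wt u=U(F+\wt F)u+\wt F^2(u-\wt u)
\]
and use \eqref{ata}, with an error $O^*(t/r)=O^*(\Lambda)$. We obtain
\[
\im\Big[2i\,d(a)h(0)+(u-\wt u)(a)-\sum_{k\ge2}\widehat\beta_k^2\,u(a_k)\Big]=O^*(\Lambda).
\]
By \eqref{contres}, the same expression vanishes when $h(0)$ and $\widehat\beta_k$ are replaced by $2(\mathcal A-\wt{\mathcal A})$ and $\beta_k$. With \eqref{betak}, this gives
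\[
\re h(0)=2\re(\mathcal A-\wt{\mathcal A})+O^*(\Lambda/d(a)).
\]
The proposition follows from \eqref{tips}, because $t/r\lel\Lambda$.
\end{proof}

\subsection{Integrating the logarithmic derivatives}\label{s36}
All our hypotheses are invariant under rotation of the grid by $\frac\pi2$ about a face. So any estimate for the step $+2$ also holds for the steps $-2$ and $\pm2i$.

\begin{proof}[\textbf{Proof of Theorem~\ref{step}}]
Put $a=a_1$, $\wt\Omega=\Omega$, $t=1$ and $\Lambda=\Lambda(\Omega,a)$, and choose $\phi$ with $\phi(a)=i$. The first part of the proof of Lemma~\ref{apriori} gives $|H_F|,|H_{\wt F}|\lel1$. Hence the expansions \eqref{ata}--\eqref{atak} of $F$ and $\wt F$ hold.

There is now only one scale, so \eqref{book} reads $J\lel\Lambda$ for every bounded test function. Steps 1 and 2 use nothing else, and they give \eqref{betak}.

Apply the approximate residue theorem to $F^2$, with the function $u$ of Step 3. Let $u_0$ be the constant term of $u$ at $a$. Then
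\[
\im\Big[2iR\,g(0)+u_0-\sum_{k\ge2}\widehat\beta_k^2\,u(a_k)\Big]=O^*(\Lambda).
\]
Comparing with \eqref{contres} gives $\re g(0)=2\re\mathcal A+O^*(\Lambda/R)$. By \eqref{tips} and \eqref{Lrange},
\[
\log F(a+\tfrac32)=2\re\mathcal A+O^*(\Lambda/R).
\]
The left side is the increment of $\log\E^+_\Omega[\sigma_{a_1}\dots\sigma_{a_n}]$ under $a_1\mapsto a_1+2$. By \eqref{cft}, the increment of $\log\langle\sigma_{a_1}\dots\sigma_{a_n}\rangle_\Omega$ is $2\re\mathcal A+O(R^{-2})$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{comp}}]
Write $\sigma_A=\sigma_{a_2}\dots\sigma_{a_n}$, and put
\[
q_1(a)=\log\frac{\E^+_\Omega[\sigma_a\sigma_A]}{\E^+_{\wt\Omega}[\sigma_a]\,\E^+_\Omega[\sigma_A]},\qquad q(a)=\log\frac{\langle\sigma_a\sigma_A\rangle_\Omega}{\langle\sigma_a\rangle_{\wt\Omega}\langle\sigma_A\rangle_\Omega}.
\]
We must bound $q_1(o)-q(o)$. Note that $q_1=0$ at exterior faces. By Proposition~\ref{facts}(2),
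\begin{equation}\label{incr}
q_1(a+2)-q_1(a)=\log\Big(1+\frac{U(a+\frac32)}{\wt F(a+\frac32)}\Big).
\end{equation}

The function $q$ is explicit by \eqref{cft}. If $\wt\Omega=\Omega$, then $e^{2q}$ is a convex combination, with weights independent of $a$, of the functions $\cosh(\frac12\sum_{k\ge2}\mu_kg_\Omega(a,a_k))$. If $n=1$, then
\[
e^{8q}=\frac{\im\Psi(w)}{|\Psi'(w)|\im w},\qquad\Psi=\wt\phi\circ\psi,\quad w=\phi(a).
\]
In both cases, reflection shows that $q$ has bounded $C^2$ norm as a function of $w$ in $N_3$, and that it vanishes on $\R$. Hence
\begin{equation}\label{qb}
|q(a)|\lesssim|\phi(a)|,\qquad|\nabla^2q(a)|\lesssim|\phi(a)|/d(a)^2 .
\end{equation}

Consider the curve whose image under $\phi$ runs horizontally from $\phi(o)$ to $i$ and then vertically down. Stop it when $d\le10$ for the first time. By Lemma~\ref{geod}, this happens at a height at least $R^{-2}$. So the curve has hyperbolic length $O(\log R)$, and $d\le R^C$ along it.

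Follow the curve by a path of faces with steps $\pm2,\pm2i$. Then continue for $O(1)$ further steps, until an exterior face is reached. Along the whole path, $\sum1/D\lesssim\log R$. Let $a_*$ be the first face of the path with $|\phi(a_*)|<t_0$. By \eqref{scales} and \eqref{koebe}, we have $t\asymp t_0$ at $a_*$ and at all later faces of $\Omega$ on the path.

Before $a_*$, Proposition~\ref{deriv} applies. By \eqref{tips},
\[
\wt F(a+\tfrac32)=1+O^*(1/d(a)),\qquad U(a+\tfrac32)=O^*(t/d(a)).
\]
So \eqref{incr} equals $U(a+\frac32)+O^*(t/d(a)^2)$. By \eqref{qb}, the increment of $q$ is $2\re(\mathcal A-\wt{\mathcal A})+O(t/d(a)^2)$. Since $t/d(a)\lel\Lambda$, each step changes $q_1-q$ by $O^*(\Lambda/d(a))$. Summing over the steps,
\[
q_1(o)-q(o)=q_1(a_*)-q(a_*)+O^*(\Lambda).
\]

From $a_*$ on, Lemma~\ref{apriori} gives $|H_U|\lel t_0^2$ near $a$. Hence $|U(a+\frac32)|\lel t_0/D(a)$. This follows from \eqref{reg} and Lemma~\ref{local}(ii) when $d(a)$ is large, and from \eqref{Hdef} otherwise. Both $F(a+\frac32)$ and $\wt F(a+\frac32)$ are bounded above and below by Griffiths' inequalities. Summing \eqref{incr} up to the exterior face gives $|q_1(a_*)|\lel t_0$. By \eqref{qb}, also $|q(a_*)|\lesssim t_0$.

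Thus $|q_1(o)-q(o)|\lel t_0=R^\varepsilon\Lambda$. Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\end{document}
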